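\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem}
\usepackage[colorlinks=true]{hyperref}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\1}{\mathbf1}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\Imag}{\operatorname{Im}}
\DeclareMathOperator{\dist}{dist}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem*{defi*}{Definition}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Quasimodes hidden from geometric control]{Quasimodes of infinite order vanishing on a set of geometric control}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a measurable set, the geometric control condition asks that almost every ray spend a uniformly positive time in the set. We construct a smooth simply connected planar domain and a time-independent open subset which satisfies this condition, and on which a sequence of Dirichlet quasimodes of infinite order vanishes identically. Thus the condition implies neither observability of waves, in any time and with any loss of derivatives, nor any polynomial decay rate for damped waves, nor observability of the Schr\"odinger equation. The proof combines the Talbot effect with lenses made of nearly flat mirrors at grazing incidence.
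\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Observability, geometry, and rough sets}

Throughout, $\Omega\subset\R^2$ is a bounded domain with $C^\infty$ boundary, and functions are complex-valued. Given a damping $0\le a\in L^\infty(\Omega)$, we study
\begin{equation}\label{eq:wave}
\begin{cases}
\partial_t^2u-\Delta u+a\,\partial_tu=0&\text{in }(0,\infty)\times\Omega,\\
u=0&\text{on }(0,\infty)\times\partial\Omega,\\
(u,\partial_tu)|_{t=0}=(u_0,u_1)\in H_0^1(\Omega)\times L^2(\Omega).
\end{cases}
\end{equation}
The energy $E[u](t):=\frac12\int_\Omega(|\nabla u|^2+|\partial_tu|^2)$ is nonincreasing. A measurable set $\omega\subset\Omega$ observes the waves in time $T$ if the solutions with $a=0$ satisfy
\begin{equation}\label{eq:obs}
E[u](0)\le C\int_0^T\!\!\int_\omega|\partial_tu|^2.
\end{equation}

Suppose that $\omega$ is open and is met by every generalized ray within a fixed time. Then \eqref{eq:obs} holds and damping on $\omega$ gives exponential decay, by Rauch--Taylor \cite{RT} and Bardos--Lebeau--Rauch \cite{BLR}. The Schr\"odinger equation is then observable in every positive time, by Lebeau \cite{Le92}. With no geometric hypothesis, the energy of regular data still decays logarithmically \cite{Le96}, even when the damping region only has positive measure \cite{BM}.

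For rough sets, meeting a ray has to be replaced by an averaged condition. Burq--G\'erard \cite{BG} introduced such a condition on closed manifolds, proved it necessary for uniform stabilization, and conjectured that it is sufficient. Positive results on tori cover polygonal and polyhedral dampings \cite{BG,Ro} and dampings in $H^{1/2}(\mathbb T^2)$ \cite{JS}. A Euclidean form of the question is posed in \cite{GJM}.

We use the formulation for domains given by Xiang \cite{Xi} and Niu--Xiang \cite{NX}. A \emph{regular ray} is a unit-speed billiard trajectory $\gamma:\R\to\overline\Omega$ which meets the boundary only transversally and at a discrete set of times. Almost every initial state, for Liouville measure, generates a regular ray; see \cite[Appendix~B]{Xi}.

\begin{defi*}
A measurable set $\omega\subset\Omega$ satisfies the \emph{essential geometric control condition} if there are $T,\eta>0$ such that
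\begin{equation}\tag{GCC}\label{eq:gcc}
\int_0^T\1_\omega(\gamma(t))\dd t\ge\eta\quad\text{for almost every regular ray }\gamma.
\end{equation}
\end{defi*}

When the set is allowed to depend on time, the corresponding condition does not imply observability. This was shown on the circle by Niu--Wang--Xiang \cite{NWX}, on the interval by Huang--Xiang \cite{HX}, on the disc by Xiang \cite{Xi}, and on every smooth planar domain by Niu--Xiang \cite{NX}. Those sets move with the wave, and exploit cancellation between profiles that contain many time frequencies. A different time-dependent obstruction, caused by a potential, is found in \cite{LLZ}. Stabilization and Schr\"odinger control concern fixed sets and are governed by a single time frequency, so these examples do not bear on them.

\subsection{The main result}

We show that, for a fixed set, \eqref{eq:gcc} does not imply any of the three classical conclusions, even in a polynomially weakened form.

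\begin{maintheorem}
There exist a smooth bounded simply connected domain $\Omega\subset\R^2$, an open set $\omega\subset\Omega$, and $T_0,\eta>0$ with the following properties.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item Every regular ray spends time at least $\eta$ in $\omega$ during $[0,T_0]$.
\item There are $\lambda_k\to\infty$ and $u_k\in C^\infty(\overline\Omega)$, vanishing on $\partial\Omega$, such that
\begin{equation}\label{eq:main}
\|u_k\|_{L^2}=1,\qquad \|(\Delta+\lambda_k^2)u_k\|_{L^2}\le\lambda_k^{-k},\qquad u_k=0\ \text{ on }\omega.
\end{equation}
\end{enumerate}
\end{maintheorem}

\begin{cor}\label{cor:main}
Let $\Omega,\omega$ be as above, and let $\Delta$ denote the Dirichlet Laplacian. Whatever $T,m,\delta,C>0$, each of the following estimates is false.
\begin{enumerate}[label=\textup{(\alph*)},leftmargin=*]
\item \emph{(Wave observability with loss).} For all solutions of \eqref{eq:wave} with $a=0$,
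\[
\|(-\Delta)^{-m}u_0\|_{L^2}^2+\|(-\Delta)^{-m}u_1\|_{L^2}^2\le C\int_0^T\!\!\int_\omega|\partial_tu|^2.
\]
\item \emph{(Polynomial decay).} For $a=\1_\omega$, all $t\ge1$, and all data in $(H^2\cap H_0^1)\times H_0^1$,
\[
E[u](t)\le Ct^{-\delta}\|(u_0,u_1)\|_{H^2\times H^1}^2.
\]
\item \emph{(Schr\"odinger observability with loss).} For all $f\in L^2(\Omega)$,
\[
\|(-\Delta)^{-m}f\|_{L^2}^2\le C\int_0^T\!\!\int_\omega|e^{it\Delta}f|^2.
\]
\end{enumerate}
\end{cor}

\begin{remark}
There is no conflict with \cite{BLR}. A generalized ray which runs along a flat part of the boundary misses the open set $\omega$. Adjoining a null set to $\omega$ extends (i) to grazing and gliding rays, including this one; see Remark~\ref{rem:generalized}.

The domain is built for the purpose and is not convex. The proof depends on grazing reflection, so it does not decide the conjecture of \cite{BG} on manifolds without boundary. It shows that the analogous statement for smooth domains is false, together with every version of it that loses a power of the frequency.
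\end{remark}

\subsection{A brief recall of the Talbot effect}

A wave leaving a periodic grating reproduces the grating at a certain distance, shifted by half a period \cite{Ta}. The algebra behind the shift is short. On $L^2(\R_Y)$, with $D=-i\partial_Y$, set
\begin{equation}\label{eq:W}
W_1:=e^{2\pi iY},\qquad W_2:=e^{iD},\qquad W_3:=e^{-i(2\pi Y+D)}.
\end{equation}
These operators commute, and their exponents add up to zero. Nevertheless
\begin{equation}\label{eq:sign}
W_1W_2W_3=-1,
\end{equation}
as follows from $e^{i(pY+qD)}f(Y)=e^{ipq/2}e^{ipY}f(Y+q)$. Hence all three can be close to $-1$ on one wave. For a ray the corresponding product is $+1$, and this is impossible.

\subsection{The grazing construction}

The proof has four parts.

\smallskip\noindent\emph{1. A return map of order three.} We construct a periodic ray whose linear return map has order three. A screen of slits across the ray stops every nearby ray within three passages. By \eqref{eq:sign}, it lets through an eigenfunction of the quantized return map.

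\smallskip\noindent\emph{2. Strong lenses at small cost.} To contribute a fixed time to \eqref{eq:gcc}, the screen must have a fixed length. The slits must then be so wide that the wave does not diffract along them, which requires very strong lenses. A mirror of curvature $\kappa$ met at grazing angle $\alpha$ has optical power of order $\kappa/\alpha$. Thus a $C^k$-small dent in a flat wall can hold as many strong lenses as we wish.

\smallskip\noindent\emph{3. Correction to all orders.} Further mirrors in the dent remove the aberrations of the return operator up to any prescribed order. This produces $u_k$.

\smallskip\noindent\emph{4. GCC realization.} Each $k$ has its own dent. We observe everything except thin tubes around the periodic rays, and in these tubes we observe the bars of the screens.

\subsection{Beams, gratings, and mirrors}

Beam expansions along periodic rays go back to Babich--Lazutkin \cite{BL} and Ralston \cite{Ra}. Sign identities like \eqref{eq:sign} underlie the Kochen--Specker and Greenberger--Horne--Zeilinger arguments for position and momentum \cite{Cl,MP}, and our profile is a smooth relative of the grid states of \cite{GKP}. Focusing at grazing incidence is familiar from X-ray optics \cite{KB}. Writing a polynomial Hamiltonian as a sum of kicks is a standard device in accelerator optics, and billiard orbits of arbitrarily high degeneracy are constructed in \cite{Ca}. The layout of the observation set, with one packet for each scale and a one-scale ray estimate, follows \cite{Xi,NX}.

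\medskip\noindent\emph{Organization of the paper.} Section~\ref{sec:model} treats the linear model. Section~\ref{sec:quasi} builds the dents and the quasimodes. Section~\ref{sec:gcc} contains the ray estimates and the proofs of the Main Theorem and Corollary~\ref{cor:main}.

\section{The Talbot profile in the paraxial model}\label{sec:model}

\subsection{Free flights and lenses}

A unitary operator $U$ on $L^2(\R)$ is \emph{metaplectic with matrix} $\mathsf M\in SL_2(\R)$ if it preserves the Schwartz space $\mathcal S$ and
\[
U^{-1}\begin{pmatrix}Y\\D\end{pmatrix}U=\mathsf M\begin{pmatrix}Y\\D\end{pmatrix}.
\]
Every matrix arises in this way and determines $U$ up to a constant factor, and composition corresponds to the matrix product \cite[Chapter~4]{Fo}. The free flight $e^{-ilD^2/2}$ and the lens $e^{-icY^2/2}$ have matrices
\[
\mathsf T_l:=\begin{pmatrix}1&l\\0&1\end{pmatrix},\qquad
\mathsf L_c:=\begin{pmatrix}1&0\\-c&1\end{pmatrix}.
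\]
For $P\ge1$, the return matrix we aim for is
\begin{equation}\label{eq:MP}
\mathsf M_P:=\begin{pmatrix}0&P^2/2\pi\\-2\pi/P^2&-1\end{pmatrix},
\qquad\text{which satisfies}\quad I+\mathsf M_P+\mathsf M_P^2=0.
\end{equation}

\begin{lemma}\label{lem:lenses}
Fix $l,l',l''>0$ and $\mathsf N\in SL_2(\R)$. There are real rational functions $c,c',c''$ of $P$ such that, for large $P$,
\[
\mathsf T_{l''}\mathsf L_{c''}\mathsf T_{l'}\mathsf L_{c'}\mathsf T_l\mathsf L_c\,\mathsf N=\mathsf M_P.
\]
\end{lemma}

\begin{proof}
Let $(p,q)\ne0$ be the second column of $\mathsf N^{-1}$. The upper right entry of $\mathsf T_{-l''}\mathsf M_P\mathsf N^{-1}$ is
\[
B=P^2q/2\pi+l''q+2\pi l''p/P^2,
\]
which is nonzero for large $P$. The upper right entry of $\mathsf L_{c''}\mathsf T_{l'}\mathsf L_{c'}\mathsf T_l\mathsf L_c$ is $l+l'-ll'c'$. Choose $c'$ to make it equal to $B$. The diagonal entries are then $1-l'c'-Bc$ and $1-lc'-Bc''$, and we match them by choosing $c,c''$. The remaining entries agree because both determinants are one.
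\end{proof}

\subsection{Constructing the profile}

The slits are given by
\[
\mathcal K:=\{t\in\R:\dist(t,\Z+\tfrac12)\le\tfrac1{10}\}.
\]

\begin{prop}\label{prop:profile}
There is $g\in\mathcal S$ with $\|g\|_{L^2}=1$, supported in $\{\dist(Y,\Z+\frac12)\le\frac1{20}\}$, such that
\[
g_P(Y):=P^{-1/2}g(Y/P)
\]
is an eigenfunction of every metaplectic operator with matrix $\mathsf M_P$.
\end{prop}

\begin{proof}
By dilation it suffices to treat $P=1$. Let $U$ have matrix $\mathsf M_1$. Conjugation by $U$ permutes the operators \eqref{eq:W} cyclically, and $U^3$ is a constant because $\mathsf M_1^3=I$. Take a smooth function $\vartheta$ on the unit circle, supported in $\{e^{2\pi it}:|t-\frac12|\le\frac1{20}\}$, with $\vartheta(-1)=1$. The operator
\[
\Pi:=\vartheta(W_1)\vartheta(W_2)\vartheta(W_3)
\]
commutes with $U$ and preserves $\mathcal S$. Every function in its range has the required support.

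The Zak transform $f\mapsto\sum_mf(Y+m)e^{-2\pi im\theta}$ is unitary onto $L^2([0,1]^2)$. It turns $W_1,W_2$ into multiplication by $e^{2\pi iY},e^{2\pi i\theta}$. By \eqref{eq:sign}, it turns $\Pi$ into multiplication by
\[
\vartheta(e^{2\pi iY})\,\vartheta(e^{2\pi i\theta})\,\vartheta(-e^{-2\pi i(Y+\theta)}).
\]
This continuous function equals one at $Y=\theta=\frac12$. Hence $\Pi\mathcal S\ne\{0\}$. This space is invariant under $U$, and it contains an eigenfunction because $U^3$ is a constant.
\end{proof}

\subsection{Rays and slits}

\begin{lemma}\label{lem:slits}
If $t_1,t_2,t_3\in\mathcal K$, then $|t_1+t_2+t_3|\ge\frac15$. If $t_0\notin\mathcal K$, then at least one third of every interval centered at $t_0$ lies outside $\mathcal K$.
\end{lemma}

\begin{proof}
The sum lies within $\frac3{10}$ of $\Z+\frac12$, which proves the first assertion. On one side of $t_0$, the gap containing $t_0$ extends for a length at least $\frac25$. It is followed by slits of length $\frac15$ alternating with gaps of length $\frac45$. So at least two thirds of the half-interval on that side lies outside $\mathcal K$.
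\end{proof}

\section{Quasimodes on a smooth bounded domain}\label{sec:quasi}

\setcounter{subsection}{-1}
\subsection{From the model to a domain: the intuition}

We fix $k\ge1$ and construct the $k$th dent and quasimode. The grazing angle $\alpha$ and the wavelength parameter $h$ are tied to one small parameter:
\begin{equation}\label{eq:scales}
\alpha:=\eps^k,\qquad h:=\eps^{2k+2},\qquad\text{so that}\quad\sqrt h=\alpha\eps.
\end{equation}
A beam of width $\sqrt h$ leaves a footprint of length $\eps$ on the wall. Moving the wall by $h/\alpha=\alpha\eps^2$ changes its phase by order one. Such a displacement, spread over the footprint, has $C^k$ norm of order $\eps^2$. We can therefore afford any phase change whose size is a fixed power of $P$, provided that $\eps$ is a much higher negative power of $P$. Errors $O(P^{-\infty})$ are then still $O(h^\infty)$.

Constants in this section may depend on $k$. We fix a real $\chi\in C_c^\infty((-2,2))$ equal to one on $[-1,1]$.

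\subsection{Geometric preliminaries}\label{subsec:geometry}

\noindent\emph{The unperturbed domain.} Fix a smooth bounded domain
\[
\Omega_0=\{(x,y):|x|<1,\ b_0(x)<y<b^+(x)\}
\]
with the following properties. The functions $b_0,b^+$ are even and smooth on $(-1,1)$, and $b^+>0$. The \emph{floor} $b_0$ vanishes on $[-\frac12,\frac12]$ and is negative elsewhere. Near $(\pm1,0)$, the boundary is an arc of the circle of center $(\pm\frac19,0)$ and radius $\frac89$. These arcs are the \emph{end mirrors}.

Fix $0<\rho\le10^{-3}$ so small that $\partial\Omega_0\cap\{|y|\le2\rho\}$ consists of arcs of the end mirrors and of a part of the floor over $|x|\le\frac35$ on which $|b_0'|\le\frac1{20}$.

For $q<\frac13$ close to $\frac13$, define $\sigma_\pm$ and $q'$ by
\[
\sigma_+=\frac1{1-q},\qquad \sigma_-=\frac1{1+q'},\qquad \sigma_++\sigma_-=\frac94.
\]
Since $2/(1-q^2)<\frac94$, we have $q'<q$. Also $q'\to\frac13$ as $q\to\frac13$. We may thus choose $q_k\uparrow\frac13$ and pairwise disjoint open intervals $I_k\subset(\frac3{10},\frac13)$ containing $[q_k',q_k]$. For these values, $1.4<\sigma_+<1.5$ and $0.75<\sigma_-<0.85$.

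\smallskip\noindent\emph{The polygon.} Let $q=q_k$ and let $n\ge4$ be an even integer. The lines $1-\sigma_-(1+x)$ and $1-\sigma_+(1-x)$ vanish at $q'$ and $q$, respectively. By repeatedly cutting the corner of their maximum, we obtain a convex piecewise affine function $G_0$ with exactly $n$ corners $x_1<\dots<x_n$ in $(q',q)$, whose first and last pieces lie on these lines. It is negative exactly on $(q',q)$.

For small $\alpha$, let $p_0$ and $p_{n+1}$ be the points of height $\alpha$ on the left and right end mirrors. Draw the line through $p_{n+1}$ with angle of inclination $\alpha\sigma_+$, and the line through $p_0$ with angle of inclination
\[
-\bigl(2\arcsin(9\alpha/8)-\alpha\sigma_+\bigr)=-\alpha\sigma_-+O(\alpha^3).
\]
Let $p_n$ and $p_1$ be the points of these lines above $x_n$ and $x_1$, respectively. Put $p_j:=(x_j,\alpha G_0(x_j))$ for $1<j<n$. The path $p_0\cdots p_{n+1}$ is the graph of a function $\alpha G_\alpha$ with $G_\alpha\to G_0$.

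We follow this path by its image under $x\mapsto-x$. This gives a closed polygon, whose sides we call \emph{legs}. It obeys the reflection law at the end mirrors, since the radius through $p_{n+1}$ has inclination $\arcsin(9\alpha/8)$.

\smallskip\noindent\emph{The dent without lenses.} There are $F_\alpha\le0$, bounded in $C_c^\infty(I_k)$, such that the graph of $\alpha F_\alpha$ is, over a fixed neighborhood of each $x_j$, the line through $p_j$ making equal angles with the two legs, and
\begin{equation}\label{eq:clear}
G_\alpha(x)-F_\alpha(x)\ge c\min_j|x-x_j|,\qquad c>0.
\end{equation}
Indeed, for $\alpha=0$ the prescribed slope is the mean of the adjacent slopes of $G_0$, and $G_0(x_j)<0$. A partition of unity then gives $F_0$. We obtain $F_\alpha$ by adding affine functions of size $O(\alpha)$, cut off near the $x_j$.

\smallskip\noindent\emph{The half-trip.} Let $o$ be the point of the leg $p_np_{n+1}$ above $x=\frac45$, and let $o'$ be its image under $x\mapsto-x$. The two legs through $o$ and $o'$ are the \emph{screen legs}. The \emph{half-trip} is the path $o',p_0,p_1,\dots,p_n,o$. Its successive lengths $l_0,\dots,l_{n+1}$ are analytic in $\eps$ and positive at $\eps=0$. Their sum $\ell$ tends to $2$.

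On each leg we use Cartesian coordinates $(s,\sqrt h\,Y)$, where $s$ increases along the leg and $Y=0$ on it. The $Y$ axis points upward on the screen legs and is carried from one leg to the next by reflection. Since $n$ is even, this is consistent and is invariant under $x\mapsto-x$.

\smallskip\noindent\emph{Coordinates at a reflection.} At $p_j$, $0\le j\le n$, take Cartesian coordinates $(X,Z)$ with $Z$ along the inward normal. Measure $s$ from $p_j$, and use the signs $-$ and $+$ for the incoming and outgoing legs. For one orientation of $X$, there is $\beta\in(0,\pi)$ such that
\[
s^\pm=X\cos\beta\pm Z\sin\beta,\qquad \sqrt h\,Y^\pm=X\sin\beta\mp Z\cos\beta.
\]
For $j\ge1$, the ratio $\sin\beta/\alpha$ is analytic in $\eps$ and positive at zero. For $j=0$, the difference $|\beta-\pi/2|$ is comparable to $\alpha$. In both cases $\tau:=\sqrt h\cot\beta$ is analytic in $\eps$ and vanishes at zero.

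The \emph{mirror with shape} $\phi$ is the curve
\begin{equation}\label{eq:mirror}
X=\frac{\sqrt h\,Y}{\sin\beta},\quad Z=\frac{h\,\phi(Y)}{2\sin\beta},
\qquad\text{on which}\qquad
s^\pm=\tau Y\pm\frac{h\phi}2,\quad Y^\pm=Y\mp\frac{\tau\phi}2.
\end{equation}
Our shapes are series $\phi=\sum_{r\ge0}\eps^r\phi^r(Y)$ of real polynomials, with $\phi^0=cY^2/2$. The end mirror has this form, with $c=c_0:=\frac94$ and $\deg\phi^r\le r+2$.

\subsection{Formal beams and reflections}

Let $\mathcal D$ be the algebra of differential operators in $Y$ with polynomial coefficients. Degree means total degree in $(Y,D)$. A \emph{formal operator} is a series $U(1+\sum_{r\ge1}\eps^rQ_r)$ with $U$ metaplectic and $Q_r\in\mathcal D$. Conjugation by $U$ preserves $\mathcal D$ and the degree, so formal operators form a group. A \emph{formal profile} is a formal operator applied to a Schwartz function. We write $[\,\cdot\,]_N$ for truncation after the term in $\eps^N$.

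Expanding in powers of $\eps$, set
\[
J:=(1-hD^2)^{1/2},\qquad \Lambda:=\frac{J-1}h=-\frac{D^2}2+O(h),\qquad \mathcal E_s:=e^{is\Lambda}.
\]
In the coordinates of a leg,
\begin{equation}\label{eq:paraxial}
(\Delta+h^{-2})(e^{is/h}A)=h^{-1}e^{is/h}(2i\partial_s+\partial_Y^2+h\partial_s^2)A.
\end{equation}
Thus $e^{is/h}\mathcal E_sf$ is a formal solution of the Helmholtz equation. Its profile at $s=l$ is $e^{il/h}\mathcal E_lf$. The constants $e^{il/h}$ are carried along and never expanded.

By \eqref{eq:mirror} and Taylor expansion, the restriction of this solution to a mirror is $e^{i\tau Y/h}\mathcal B^\pm f$, where $f$ is the profile at the vertex and
\begin{equation}\label{eq:B}
\mathcal B^\pm:=e^{\pm i\phi/2}\sum_{p,q\ge0}\frac{(\tau Y\pm h\phi/2)^p(\mp\tau\phi/2)^q}{p!\,q!}\,(i\Lambda)^p\partial_Y^q.
\end{equation}
The Dirichlet condition therefore reads $f^+=\mathcal Rf^-$, with
\[
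\mathcal R:=-(\mathcal B^+)^{-1}\mathcal B^-=-e^{-icY^2/2}(1+O(\eps)).
\]

\subsection{From formal beams to approximate solutions}

We allow the data to depend on a large parameter $L$, with bounded degrees. We call the shapes and profiles \emph{tempered} if the following conditions hold.
\begin{itemize}[leftmargin=*]
\item All coefficients of the $\phi^r$, of the $Q_r$, and of the metaplectic matrices are bounded by powers of $L$.
\item For $|s|\le3$, each derivative in $(s,Y)$ of the leading term of $\mathcal E_sf$ is bounded by a power of $L$, and is $O(L^{-\infty})$ on $|Y|\ge L$.
\end{itemize}
Data independent of $L$ are tempered. We always take
\begin{equation}\label{eq:K}
L^{-K}\le\eps\le2L^{-K},
\end{equation}
and exponents written $C$ are independent of $K$. The \emph{beam of order $N$} with profile $f$ is
\begin{equation}\label{eq:beam}
v:=e^{is/h}\chi(Y/L)\,[\mathcal E_sf]_N.
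\end{equation}

\begin{lemma}\label{lem:beam}
Fix $N$ and tempered data. If $K$ is large, then the following hold as $L\to\infty$, for $|s|\le3$.
\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item $(\Delta+h^{-2})v=O(h^{-1}\eps^N)$.
\item $h\Imag\int\overline v\,\partial_sv\dd Y=[\langle Jf,f\rangle]_N+O(\eps^N)$.
\item Suppose that the profiles of $v^\pm$ at a vertex satisfy $f^+=\mathcal Rf^-$ modulo $\eps^{N+1}$. On the part $|Y|\le3L$ of the mirror, $v^-+v^+=e^{i\tau Y/h}e(Y)$ with $\|e\|_{C^2}=O(\eps^N)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each coefficient of $\mathcal E_sf$ is an element of $\mathcal D$, polynomial in $s$, applied to the leading term. Hence the cutoff in \eqref{eq:beam} causes errors $O(L^{-\infty})=O(\eps^\infty)$. Parts (i) and (ii) follow from \eqref{eq:paraxial}, the identity $(1-ih\partial_s)\mathcal E_s=J\mathcal E_s$, and the formal unitarity of $\mathcal E_s$. The truncation errors are $O(\eps^{N+1}L^C)$.

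For (iii), note that $s^\pm$, $Y^\pm-Y$ and $\phi-\phi^0$ are $O(\eps L^C)$ on $|Y|\le3L$, together with their derivatives. Apply Taylor's formula to order $N$ in these quantities, and also in the distance to the vertex if the profile is prescribed at another point of the leg. The terms of order at most $N$ are those of $\mathcal B^-f^-+\mathcal B^+f^+$, so they vanish. The remainder is $O(\eps^{N+1}L^C)$ in $C^2$. It remains to take $K\ge C$.
\end{proof}

\begin{lemma}[Conservation of flux]\label{lem:flux}
For every shape, $\mathcal R^*J\mathcal R=J$ as formal series.
\end{lemma}

\begin{proof}
Fix the polynomials $\phi^r$, a function $f^-\in\mathcal S$, and an arbitrary $N$. Put $f^+:=\mathcal Rf^-$ and let $L\to\infty$. Work in the region above the mirror with shape $\chi(Y/3L)[\phi]_N$, and set
\[
v:=\chi(2s^-)v^-+\chi(2s^+)v^+.
\]
By \eqref{eq:mirror}, the beams meet this mirror only where $|Y|\le3L$. Above it, $v^\pm$ vanishes for $\pm s^\pm\le-\frac14$. The two legs make an angle at least $c\alpha$, which is much larger than $\sqrt hL$. So where either cutoff varies, the other term of $v$ vanishes.

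Green's formula and Lemma~\ref{lem:beam}(iii) give $\Imag\int\overline v(\Delta+h^{-2})v=O(h^{-2}\eps^N)$. By parts (i) and (ii), up to an error of the same size this integral equals
\[
\sum_\pm\int_{\pm s>0}\partial_s\bigl(\chi(2s)^2\bigr)\Imag\int\overline{v^\pm}\,\partial_sv^\pm\sqrt h\dd Y\dd s
=h^{-1/2}\bigl[\langle Jf^-,f^-\rangle-\langle Jf^+,f^+\rangle\bigr]_N+O(h^{-1/2}\eps^N).
\]
Since $N$ is arbitrary, the series in brackets vanishes. Polarization completes the proof.
\end{proof}

\subsection{Correcting the return operator}

Given shapes $\phi_1,\dots,\phi_n$ at $p_1,\dots,p_n$, the half-trip multiplies profiles by $e^{i\ell/h}\mathcal M$, where
\[
\mathcal M:=\mathcal E_{l_{n+1}}\mathcal R_n\mathcal E_{l_n}\cdots\mathcal R_1\mathcal E_{l_1}\mathcal R_0\mathcal E_{l_0}.
\]

\begin{prop}\label{prop:correct}
For every $N$ there is an even $n$ with the following property. For large $P$ there are shapes $\phi_j=\sum_{r\le N}\eps^r\phi_j^r$, $1\le j\le n$, of bounded degree and with coefficients rational in $P$, such that
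\[
J^{1/2}\mathcal MJ^{-1/2}=U\pmod{\eps^{N+1}},
\]
where $U$ is metaplectic with matrix $\mathsf M_P$.
\end{prop}

\begin{proof}
Write $J^{1/2}\mathcal MJ^{-1/2}=U(1+\sum_{r\ge1}\eps^rQ_r)$.

\smallskip\noindent\emph{Step 1. The number of mirrors.} Suppose that, for $j\ge1$, the $\phi_j^{r'}$ with $r'<r$ have degree at most $d$, and that $\phi_j^r=0$. By \eqref{eq:B}, the coefficients of order at most $r$ in each factor of $J^{1/2}\mathcal MJ^{-1/2}$ have degree bounded in terms of $r,d,k$. Each term of $Q_r$ is a product of at most $r$ metaplectic conjugates of such coefficients. Thus $\deg Q_r$ has a bound \emph{independent of $n$}.

Starting with $d_0=2$, let $d_r\ge d_{r-1}$ be such a bound for $d=d_{r-1}$. Choose an even $n\ge d_N+4$.

\smallskip\noindent\emph{Step 2. The lenses.} Take $\phi_j^0=c_jY^2/2$, with $c_j=0$ for $1\le j\le n-3$. Choose the last three $c_j$ by Lemma~\ref{lem:lenses}, so that $U$ has matrix $\mathsf M_P$.

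Let $V_j$ be the metaplectic part of the propagation from $o'$ to $p_j$, and put $Y_j:=V_j^{-1}YV_j$. For $1\le j\le n-3$, these are real linear combinations of $Y,D$ which do not depend on $P$. They are pairwise nonproportional, since the corresponding $V_j$ differ by free flights of nonzero length.

\smallskip\noindent\emph{Step 3. The aberrations.} Let $1\le r\le N$. Suppose that the lower-order terms have been chosen, with degrees at most $d_{r-1}$, so that $Q_1=\dots=Q_{r-1}=0$. By Lemma~\ref{lem:flux}, the series $J^{1/2}\mathcal MJ^{-1/2}$ is formally unitary. Hence $Q_r+Q_r^*=0$. So $-iQ_r$ is the Weyl quantization of a real polynomial of degree at most $d_r$.

By the Vandermonde determinant, the $m$th powers of $m+1$ pairwise nonproportional linear forms span the binary forms of degree $m$. Weyl quantization maps a power of a linear form to the same power of the corresponding operator. Therefore
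\[
-iQ_r=\sum_{j=1}^{n-3}\phi_j^r(Y_j)
\]
for real polynomials $\phi_j^r$ of degree at most $d_r$, obtained from $Q_r$ by a fixed linear map.

Add $\eps^r\phi_j^r$ to $\phi_j$. Outside the exponential in \eqref{eq:B}, each occurrence of $\phi$ carries a factor $\tau$ or $h$. So $\mathcal R_j$ is multiplied by $1-i\eps^r\phi_j^r(Y)$ modulo $\eps^{r+1}$. This leaves the lower coefficients unchanged and replaces $Q_r$ by $Q_r-i\sum_j\phi_j^r(Y_j)=0$. All coefficients produced are polynomials in the $c_j$, hence rational in $P$.
\end{proof}

\subsection{Realizing the profile}\label{subsec:realize}

Set $N:=(2k+2)(k+6)$, so that $\eps^N=h^{k+6}$. Take $n$ and the $\phi_j$ from Proposition~\ref{prop:correct}. Choose $C_0$ so that, for large $P$, the leading matrix of propagation between any two points at most five half-trips apart has norm at most $P^{C_0}$. Put
\[
L:=P^{C_0+2},\qquad f:=J^{-1/2}g_P.
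\]
The profiles obtained by propagating $f$ are tempered. Indeed, their leading terms $\psi$ satisfy $\|Y^pD^q\psi\|_{L^2}\le C_{pq}(L/P)^{p+q}$. By Sobolev's inequality, $|D^q\psi|\le C_{pq}L^{q+1}P^{-p}$ on $|Y|\ge L$ for every $p$.

By Proposition~\ref{prop:profile}, $Ug_P=\mu g_P$ with $|\mu|=1$. As $\eps$ ranges over \eqref{eq:K}, the continuous function $\ell/h$ varies by more than $2\pi$. We choose $\eps$ so that $\mu e^{i\ell/h}=1$. Then
\begin{equation}\label{eq:closed}
e^{i\ell/h}\mathcal Mf=f\pmod{\eps^{N+1}}.
\end{equation}

In the graph of $\alpha F_\alpha$, replace the straight piece at each $p_j$ by the mirror with shape $\chi(Y/L^3)\phi_j(Y)$. The modification has length $O(\eps L^3)$. By \eqref{eq:mirror}, it satisfies
\begin{equation}\label{eq:size}
\partial_X^mZ=O(\alpha\eps^{2-m}L^C),\qquad 0\le m\le k.
\end{equation}
For large $K$ and $P$, the result is the graph of a function $b_k\le0$ in $C_c^\infty(I_k)$, with $b_k\le\alpha F_\alpha+\alpha\eps$. This is the $k$th dent.

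For a leg of length $l$, let $\mathcal T(A)$ be the rectangle $\{-\sqrt\eps\le s\le l+\sqrt\eps,\ |Y|\le A\}$. The \emph{bars} $B_k$ consist of the open set
\[
\{|s-s(o)|<\tfrac1{20},\ |Y|<3L^2,\ Y/P\notin\mathcal K\},
\]
in the coordinates of the leg through $o$, and of its image under $x\mapsto-x$. The $k$th \emph{hidden region} is the compact set
\[
H_k:=\bigcup_{\text{legs}}\mathcal T(4L)\setminus B_k\subset\{|y|\le2\alpha\}.
\]
Over each interval of the zone $\mathcal Z:=\{0.7\le|x|\le0.9\}$ there are exactly two legs. Their heights are $\alpha(1-\sigma_\pm(1-|x|)+o(1))$. Hence, for large $K$ and $P$,
\begin{equation}\label{eq:zone}
\text{over $\mathcal Z$, the rectangles $\mathcal T(3L^2)$ are disjoint and lie in }\{\alpha/2\le y\le\alpha\}.
\end{equation}

\begin{theorem}\label{thm:realize}
Fix $k$ and a sufficiently large $K$. Then $\|b_k\|_{C^k}\to0$ as $P\to\infty$, and the following holds for all large $P$. Let $\Omega=\{|x|<1,\ b<y<b^+\}$, where $b\le0$ is any smooth even function equal to $b_k$ on $I_k$ and to $b_0$ on $|x|\ge\frac13$.
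\begin{enumerate}[label=\textup{(\roman*)},leftmargin=*]
\item \emph{(Clearance).} For $1\le A\le3L^2$, each rectangle $\mathcal T(A)$ meets $\partial\Omega$ only in the parts $|Y|\le A+1$ of the mirrors at its two ends. Its short sides lie outside $\overline\Omega$.
\item \emph{(Quasimode).} There is $u_k\in C^\infty(\overline\Omega)$, supported in $H_k$ and vanishing on $\partial\Omega$, with $\|u_k\|_{L^2}=1$ and $\|(\Delta+h^{-2})u_k\|_{L^2}\le h^k$.
\end{enumerate}
\end{theorem}

\begin{proof}
The coordinates $(X,Z)$ differ from $(\pm x,y)$ by a translation and a rotation through $O(\alpha)$. So \eqref{eq:scales} and \eqref{eq:size} give $\|b_k\|_{C^k}=O(\alpha+\eps^2L^C)\to0$.

\smallskip\noindent\emph{Step 1. Clearance.} By symmetry, consider a leg of $p_0\cdots p_{n+1}$. Its rectangle has half-width $\alpha\eps A=o(\alpha\sqrt\eps)$, and $b\le\alpha F_\alpha+\alpha\eps$ everywhere. By \eqref{eq:clear}, the rectangle can meet $\partial\Omega$ only within $2\sqrt\eps$ of the ends of the leg.

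Near a vertex on the floor, the boundary is a mirror whose shape is $O(L^C)$. There \eqref{eq:mirror} gives $Y^\pm=Y+O(\eps L^C)$. On the short side, $Z=-\sqrt\eps\sin\beta+O(\alpha\eps A)$, which is below the mirror. At an end mirror the incidence is almost normal, and both assertions are immediate.

\smallskip\noindent\emph{Step 2. The closed beam.} Put the beam of order $N$ with profile $f$ at $o$ on the leg $p_np_{n+1}$. On the legs from $p_0$ to $p_n$, put the beams whose profiles are obtained by propagating $f$ from $o'$. On the remaining legs, put the images of these beams under $x\mapsto-x$. Restrict each beam to $\mathcal T(2L)\cap\overline\Omega$, extend it by zero, and let $v$ be the sum.

By (i), $v$ is smooth on $\overline\Omega$. The hypothesis of Lemma~\ref{lem:beam}(iii) holds at $p_0,\dots,p_{n-1}$ by construction, at $p_n$ by \eqref{eq:closed}, and at the other vertices by symmetry. Consequently,
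\[
(\Delta+h^{-2})v=O(h^{k+5}),\qquad \|v|_{\partial\Omega}\|_{C^2}=O(h^{k+4}).
\]
Moreover $\|v\|_{L^2}^2\ge c\sqrt h$, by \eqref{eq:zone} and $\|g_P\|_{L^2}=1$.

\smallskip\noindent\emph{Step 3. Vanishing on the bars.} Measure $s$ from $o$. On the screen leg, the leading term is
\[
\psi(s,Y)=P^{-1/2}\bigl(e^{-isP^{-2}D^2/2}g\bigr)(Y/P).
\]
Expand in powers of $sP^{-2}$. Each term is a derivative of $g$, so it vanishes where $\dist(Y/P,\Z+\frac12)\ge\frac1{15}$. On this set, $\psi$ and all its derivatives are therefore $O(P^{-\infty})=O(h^\infty)$. The same is true of the beam, because its coefficients are differential operators applied to $\psi$.

Take a smooth $1$-periodic $\zeta$, equal to one outside $\mathcal K$ and to zero within $\frac1{15}$ of $\Z+\frac12$. Multiply the two screen beams by $1-\chi(20s)\zeta(Y/P)$. The bounds of Step~2 are unchanged. By \eqref{eq:zone}, $v$ now vanishes on $B_k$.

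\smallskip\noindent\emph{Step 4. The exact boundary condition.} At each mirror $Z=Z(X)$, subtract
\[
v(X,Z(X))\,\chi\bigl((Z-Z(X))/h\bigr).
\]
These corrections are supported in $H_k$ and are $O(h^{k+2})$ in $C^2$. Here we use $Z'=O(1)$ and $Z''=O(\alpha L^C)=O(1)$. The resulting function vanishes on $\partial\Omega$. After normalization, its residual is $O(h^{k+7/4})$, which is at most $h^k$ for large $P$.
\end{proof}

\section{GCC realization}\label{sec:gcc}

\setcounter{subsection}{-1}
\subsection{Sketch of the proof}

A ray that is rarely observed stays near the line $y=0$, so it crosses the zone $\mathcal Z$. There it must run inside one rectangle of one $H_k$. It then follows the $k$th polygon for three passages through the screens. Its three offsets add up to almost zero, so one of them lies on a bar.

\subsection{The estimate at one scale}

\begin{prop}\label{prop:one}
In Theorem~\ref{thm:realize}, take $K$ and then $P$ sufficiently large. Suppose that at time $t_0$ a regular ray lies over $\mathcal Z$ and satisfies, in the coordinates of a leg there,
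\[
|Y|\le100L,\qquad|\xi|\le100L,\qquad\text{where }\xi:=\mathrm dY/\mathrm ds.
\]
Then it spends time at least $\frac1{30}$ in $B_k$ during $[t_0,t_0+8]$.
\end{prop}

\begin{proof}
Consider a ray with $|Y|,|\xi|\le2L^2$ along a leg. By Theorem~\ref{thm:realize}(i), its next reflection is on the mirror toward which it moves, at a point where the cutoff in the shape equals one. It crosses each mirror line only once, because its slope relative to the leg and the slope of the mirror are $O(\sqrt hL^C)=o(\sin\beta)$.

Let $(Y,\xi)$ and $(\widetilde Y,\widetilde\xi)$ describe the lines along the incoming and outgoing legs at $s^\mp=0$. Let $Y'$ be the parameter of the reflection point. By \eqref{eq:mirror}, $Y$ and $\widetilde Y$ are both $Y'+O(\eps L^C)$. The mirror has slope $\sqrt h\,\phi_j'/2$, so the reflection law is
\[
\arctan(\sqrt h\,\widetilde\xi)=\arctan(\sqrt h\,\xi)-2\arctan\bigl(\sqrt h\,\phi_j'(Y')/2\bigr).
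\]
Hence $(\widetilde Y,\widetilde\xi)=\mathsf L_{c_j}(Y,\xi)+O(\eps L^C)$. Free motion is given exactly by $\mathsf T_l$.

For large $P$, the linear orbit of the initial data has size at most $200LP^{C_0}\le L^2$ during five half-trips. By induction over the reflections, the ray follows this orbit with error $O(\eps L^C)\le1$. This holds for either direction of travel.

During $[t_0,t_0+8]$ the ray therefore makes three consecutive complete passages through the screens. Let $Y^{(1)},Y^{(2)},Y^{(3)}$ be its offsets at $o$ or $o'$. By \eqref{eq:MP},
\[
|Y^{(1)}+Y^{(2)}+Y^{(3)}|\le3<P/5.
\]
By Lemma~\ref{lem:slits}, some $Y^{(i)}/P$ lies outside $\mathcal K$. During that passage, $Y$ is affine in $s$ on an interval of length $\frac1{10}$ and takes the value $Y^{(i)}$ at the midpoint. The second part of the lemma shows that at least one third of this interval is spent in $B_k$.
\end{proof}

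\subsection{GCC for the fixed observation region}

For $k=1,2,\dots$, choose $K$ and $P$ so that Theorem~\ref{thm:realize} and Proposition~\ref{prop:one} apply. Writing $\alpha_k,h_k$ for the resulting scales, we also require
\[
\|b_k\|_{C^k}\le2^{-k}\rho,\qquad \alpha_1\le\rho/2,\qquad \alpha_{k+1}\le10^{-3}\alpha_k.
\]
Define
\begin{gather*}
b(x):=b_0(x)+\sum_{k\ge1}\bigl(b_k(x)+b_k(-x)\bigr),\qquad
\Omega:=\{|x|<1,\ b<y<b^+\},\\
\omega:=\Omega\setminus\Bigl(\{y=0\}\cup\bigcup_{k\ge1}H_k\Bigr).
\end{gather*}
The series converges in $C^\infty$, so $\Omega$ is smooth and simply connected. The intervals $I_k$ are disjoint, so Theorem~\ref{thm:realize} applies to this one domain for every $k$. The sets $H_k$ accumulate only on $y=0$, so $\omega$ is open. It contains $\Omega\cap\{|y|>\rho\}$ and, by \eqref{eq:zone}, every $B_k$.

\begin{prop}\label{prop:gcc}
Every regular ray spends time at least $\rho$ in $\omega$ during $[0,16]$.
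\end{prop}

\begin{proof}
Suppose that a regular ray $(x(t),y(t))$ spends less time in $\omega$. Since it has unit speed, $|y(t)|\le2\rho$ on $[0,16]$.

\smallskip\noindent\emph{Step 1. The ray crosses the zone.} We claim that $|x(t)|=\frac45$ for some $t\in[1,7]$.

Suppose that $|x|<\frac45$ on $[1,7]$. All reflections are then on the floor, where $|b'|\le\frac1{10}$. Thus $y$ is convex, and the variation of $\dot x$ is at most one tenth of that of $\dot y$. Convexity gives $|\dot y|\le4\rho$ on $[2,6]$. On this interval $\dot x$ therefore has constant sign and $|\dot x|\ge\frac12$. So $x$ varies by at least $2$, a contradiction.

Suppose instead that $x>\frac45$ on $[1,7]$; the case $x<-\frac45$ is symmetric. All reflections are on the right end mirror. Thus $x$ is concave, and the variation of $\dot y$ is at most one tenth of that of $\dot x$. On $[2,6]$ we get $|\dot x|\le\frac15$, and then $y$ varies by at least $2$. This contradiction proves the claim.

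The strip $|y|\le2\rho$ contains no boundary point with $0.6<|x|<0.99$. So the ray is straight for time $0.15$ on each side of the time just found. It remains in the strip, hence is nearly horizontal and crosses one interval $I$ of $\mathcal Z$ completely. Write this segment as $y=\varphi(x)$, with $\varphi$ affine.

\smallskip\noindent\emph{Step 2. The ray selects one scale.} A regular ray cannot run along $y=0$, since it would touch the floor tangentially. Thus the segment lies in $\bigcup_kH_k$ over a subset of $I$ of measure at least $0.199$.

Let $k$ be the smallest index for which it meets $H_k$. By \eqref{eq:zone}, $\varphi\ge\alpha_k/2$ somewhere on $I$, whereas all later hidden regions lie in $0\le y\le\alpha_{k+1}$. If the segment meets this last strip, then $|\varphi'|\ge2\alpha_k$. So it lies there over a set of measure at most $10^{-3}$.

The segment therefore lies in one of the two rectangles $\mathcal T(4L)$ of $H_k$ over a set of measure at least $0.09$. At a point of this set, $|Y|\le4L$ and $|\xi|\le100L$. The corresponding time $t_0$ is less than $8$. By Proposition~\ref{prop:one}, the ray spends time at least $\frac1{30}>\rho$ in $B_k\subset\omega$ before time $16$. This is a contradiction.
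\end{proof}

\begin{remark}\label{rem:generalized}
Consider any unit-speed Lipschitz curve in $\overline\Omega$ whose acceleration is the inward normal times a nonnegative measure carried by the contact times. This class includes grazing and gliding rays. Such a curve reflects specularly at transversal impacts, and Step~1 uses only the direction of the acceleration. The same proof thus shows that it spends time at least $\rho$ in the Borel set $\overline\Omega\setminus\bigcup_kH_k$, which differs from $\omega$ by a null set.
\end{remark}

\subsection{The quasimodes on the same set}

\begin{proof}[Proof of the Main Theorem]
Proposition~\ref{prop:gcc} gives (i), with $T_0=16$ and $\eta=\rho$. For (ii), take $\lambda_k:=h_k^{-1}$ and the functions $u_k$ of Theorem~\ref{thm:realize}. They are supported in $H_k$, which is disjoint from $\omega$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
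By \eqref{eq:main}, at least half of the spectral measure of $u_k$ for $-\Delta$ lies in $[0,2\lambda_k^2]$. Together with elliptic regularity, this gives
\[
\|(-\Delta)^{-m}u_k\|_{L^2}\ge c_m\lambda_k^{-2m},\qquad
\|(u_k,i\lambda_ku_k)\|_{H^2\times H^1}\le C\lambda_k^2.
\]
Let $a=0$ or $a=\1_\omega$, and let $u$ solve \eqref{eq:wave} with data $(u_k,i\lambda_ku_k)$. Since $au_k=0$, the function $e^{i\lambda_kt}u_k$ solves the same equation up to a source of $L^2$ norm at most $\lambda_k^{-k}$. The energy inequality gives
\[
\|\partial_tu(t)-i\lambda_ke^{i\lambda_kt}u_k\|_{L^2}\le t\lambda_k^{-k}.
\]
For $a=0$, it follows that $\int_0^T\!\int_\omega|\partial_tu|^2\le T^3\lambda_k^{-2k}$. This disproves (a).

For $a=\1_\omega$ and $t=\lambda_k^k$, we get $E[u](t)\ge\frac12(\lambda_k-1)^2$. Estimate (b) would bound this by $C\lambda_k^{4-k\delta}$, which is impossible for large $k$.

Finally, Duhamel's formula gives $\|e^{it\Delta}u_k-e^{-it\lambda_k^2}u_k\|_{L^2}\le t\lambda_k^{-k}$. Hence $\int_0^T\!\int_\omega|e^{it\Delta}u_k|^2\le T^3\lambda_k^{-2k}$, which disproves (c).
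\end{proof}

The theorem leaves open whether \eqref{eq:gcc} implies polynomial decay in convex or real-analytic domains, and whether the decay under \eqref{eq:gcc} can be as slow as logarithmic.

\end{document}
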